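# Pointwise equidistribution and Schmidt's counting theorem on manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove three theorems about typical points of a submanifold. First, for any diagonal flow in a simple group acting on an arithmetic quotient, almost every point of a smooth expanding submanifold equidistributes, along any prescribed separated sequence of times. This covers nondegenerate submanifolds of $\mathbb R^n$ with arbitrary weights. Second, for the standard flow we give a necessary and sufficient condition for almost sure Birkhoff genericity on any analytic submanifold, degenerate or not. Third, we prove Schmidt's asymptotic form of Khintchine's theorem, with a power saving, on all smooth nondegenerate manifolds.

## 1. Introduction

Put $N=n+1$, $X_N=\mathrm{SL}_N(\mathbb R)/\mathrm{SL}_N(\mathbb Z)$ and
$$u(y)=\begin{pmatrix}1&y\\0&I_n\end{pmatrix},\qquad a^w_t=\mathrm{diag}(e^t,e^{-w_1t},\dots,e^{-w_nt}),$$
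where $w_i>0$ and $\sum w_i=1$. Equal weights give the *standard flow*. Call $y\in\mathbb R^n$ *generic* if the forward orbit of $u(y)\mathbb Z^N$ under the standard flow equidistributes in $X_N$.

Throughout, $B\subset\mathbb R^d$ is open and smooth means $C^\infty$. A function is *flat* at a point if its Taylor series there is zero. Let $\mathcal A\subset\mathbb R^n$ be an affine subspace of positive dimension. A smooth map $y:B\to\mathcal A$ is *nondegenerate in $\mathcal A$* if $f\circ y$ is nowhere flat for every nonzero affine function $f$ on $\mathcal A$. A nonconstant analytic map on a connected domain is nondegenerate in the affine span of its image.

Let $\Xi$ be the span of the rows $(1,y)$, $y\in\mathcal A$, and put $|\Xi v|=\max\{|\xi v|:\xi\in\Xi,\ \|\xi\|=1\}$. The exponent $\omega(\mathcal A)$ is the supremum of the real $\omega$ for which $|\Xi v|\le\|v\|^{-\omega}$ has infinitely many solutions $v\in\mathbb Z^N$.

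### Previous results

Equidistribution of the expanding translates of a *measure* on a curve is due to Shah [S3, S4], P. Yang [Y] and Shah–Yang [SY1]. Less is known about *individual orbits*.

- Shi [Shi] treated orbits of horospherical subgroups of semisimple subgroups.
- Solan and Wieser [SW] treated nondegenerate analytic curves in $X_N$, for flows with abelian horospherical group. They posed as problems the extensions to non-abelian horospheres, smooth curves, other homogeneous spaces, and sparse sequences of times.
- Shah and Yang [SY2] proved that almost every point of $\mathcal A$ is generic if $\omega(\mathcal A)<n$ and $\mathcal A$ is not Liouville-approximable by certain subspaces defined over number fields. The critical case $\omega(\mathcal A)=n$ and the Liouville case remained open.

On the arithmetic side, Khintchine's zero–one law on nondegenerate manifolds is due to Beresnevich [B], Beresnevich–Yang [BY] and Beresnevich–Datta [BD]. Its weighted form is due to Beresnevich–Datta–Yang [BDY]. Huang [Hu] treated affine subspaces with $\omega(\mathcal A)<n$. Schmidt's stronger theorem [Sc] counts the solutions. It was recently extended to self-similar measures [BHZ, AG]. On manifolds, to our knowledge, asymptotic formulae were known only under additional restrictions on the manifold or the approximating function; see [DRV, Ha].

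### New results

Let $\mathbf L\le\mathrm{SL}_N$ be a connected $\mathbb Q$-group without nontrivial $\mathbb Q$-characters. Let $L=\mathbf L(\mathbb R)^\circ$, let $\Gamma$ have finite index in $L\cap\mathrm{SL}_N(\mathbb Z)$, and put $X=L/\Gamma$. Let $G\le L$ be a connected subgroup with simple Lie algebra, and let $(a_t)$ be an $\mathbb R$-diagonalizable one-parameter subgroup of $G$.

In a representation of $G$, let $\pi_+$ be the projection to the sum of the expanded eigenspaces of $a_1$. A smooth map $\phi:B\to G$ is *expanding* if $\pi_+\phi(\cdot)v$ is nowhere flat whenever $v$ is a non-fixed vector in a finite-dimensional representation of $G$.

**Theorem 1.** *Let $\phi$ be expanding, let $x\in X$, and let $(t_j)$ satisfy $\inf_j(t_{j+1}-t_j)>0$. For almost every $s\in B$, the sequence $a_{t_j}\phi(s)x$ equidistributes with respect to the homogeneous probability measure on $\overline{Gx}$. So does the orbit $(a_t\phi(s)x)_{t\ge0}$.*

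*This applies to $G=\mathrm{SL}_N(\mathbb R)$, $a_t=a^w_t$ and $\phi=u\circ y$, for every $w$ and every $y$ nondegenerate in $\mathbb R^n$.*

The linear-algebraic argument of [Y, §5] shows that an analytic curve is expanding if it lies in no weakly unstable Schubert variety and no proper partial flag subvariety. Thus Theorem 1 answers the four problems of [SW] listed above, the third for arithmetic lattices.

**Theorem 2.** *Let $y:B\to\mathcal A$ be nondegenerate in $\mathcal A$. The following are equivalent.*

1. *$y(s)$ is generic for almost every $s$.*
2. *Some point of $\mathcal A$ is generic.*
3. *$\omega(\mathcal A)\le n$, and $\mathcal A$ lies in no affine subspace of dimension $r-1$ defined over a real number field of degree $N/r\ge2$.*

This settles both cases left open in [SY2], and it applies to every connected analytic submanifold of positive dimension.

Finally, let $\psi_1,\dots,\psi_n:\mathbb N\to(0,\frac12]$ be non-increasing and let $\theta\in\mathbb R^n$. Put
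$$\mathcal N(y,Q)=\#\{1\le q\le Q:\ \mathrm{dist}(qy_i-\theta_i,\mathbb Z)<\psi_i(q)\text{ for all }i\},$$
$$\Psi(Q)=2^n\sum_{q\le Q}\psi_1(q)\cdots\psi_n(q).$$

**Theorem 3.** *Suppose that either*

*(a) $y$ is nondegenerate in $\mathbb R^n$; or*

*(b) $y$ is nondegenerate in $\mathcal A$, $\omega(\mathcal A)<n$, and $\psi_1=\dots=\psi_n$.*

*Then for almost every $s$,*
$$\mathcal N(y(s),Q)=\Psi(Q)+O_s\big(\Psi(Q)^{1-\gamma}+1\big).$$
*Here $\gamma>0$ depends only on $n$ and, in case (b), on $\omega(\mathcal A)$.*

We do not treat non-arithmetic lattices, and Theorems 1 and 2 give no rate.

### Method

A martingale argument, descending from [CE, SW], replaces each point of a diagonal orbit by a long unipotent segment. These segments equidistribute unless some integer vector stays bounded along them. As in [SW], we control such vectors by quantitative nondivergence in auxiliary representations. In Liouville situations they cannot be excluded by a measure estimate at a single time. We instead trap them in one rational subspace (Theorem 1) or in a sparse set (Theorem 2).

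For Theorem 3 we use the duality of [BY, BD]; see also [SST]. The new step is to compute local first moments asymptotically at two scales. Comparing the two gives a truncated counting function with small variance.

## 2. Tools

### 2.1. Reduction to curves

Compare the following with the fibering arguments of [BDY, Z].

**Lemma 2.1.** *Let $\mathcal F$ be a finite-dimensional space of smooth vector-valued functions, no nonzero member of which is flat at $s_0\in\mathbb R^d$. There is a polynomial curve $c$ with $c(0)=0$ such that, for $s$ near $s_0$ and $0\ne F\in\mathcal F$, the function $r\mapsto F(s+c(r))$ is nowhere flat on a fixed neighbourhood of $0$.*

*Proof.* Choose $m$ such that the $m$-jet at $s_0$ is injective on $\mathcal F$. Take $c(r)=(r^{k_1},\dots,r^{k_d})$ with $k_i=k+(m+1)^i$ and $k$ large. Each monomial of degree at most $m$ becomes a power of $r$ produced by no other monomial. So some finite jet of $F(s_0+c(r))$ at $r=0$ is injective on $\mathcal F$. This is an open condition in $(s,r)$. ∎

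By Fubini's theorem, a Borel property holding almost everywhere on each of these curves holds almost everywhere near $s_0$. So we will work with curves, smooth near a compact interval $K$. If no nonzero member of $\mathcal F$ is flat anywhere on $K$, then by compactness some finite jet is uniformly bounded below on the unit sphere of $\mathcal F$.

The non-flat zeros of a smooth function of one variable are isolated. Also, linearly independent formal power series have nonzero Wronskian. Hence in Theorems 2 and 3 we may assume:

> **(∗)** $K=[0,1]$; the vectors $y',\dots,y^{(\dim\mathcal A)}$ are independent throughout $K$; and each $y_i$ is constant or has nowhere vanishing derivative.

### 2.2. Trapping small vectors

Let $g_t(s)=a_t\phi(s)$ act on a Euclidean space $V$, with lattice $V_{\mathbb Z}$ spanned by an orthonormal basis. For a rational subspace $W$, let $p_W$ be the wedge product of a basis of $W\cap V_{\mathbb Z}$, with $p_0=1$. Thus $\|p_W\|\ge1$. Fix $m\ge1$ and $\delta>0$, and put
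$$\|v\|_{t,s}=\max_{0\le i\le m}\|\partial_s^i(g_t(s)v)\|\qquad(v\in{\textstyle\bigwedge}V).$$

At time $t$, call an interval $J\subset K$ *short* if $e^{-\delta t}\le|J|\le2e^{-\delta t}$. Call a Euclidean norm $|\cdot|_*$ on $V$ *tame* if its ratio to $\|\cdot\|$ varies by a factor of at most $e^t$. It induces a norm on each $\bigwedge^kV$.

Let $P$ be the Taylor polynomial of degree $D$, at a point of a short interval $J$, of $g_t$ acting on $\bigwedge^kV$. On any fixed dilate of $J$ we have $Pg_t^{-1}=I+O(e^{Ct-\delta Dt})$, with $C$ independent of $D$. Fix $D\ge m$ large. Then for large $t$, the functions $|g_tv|_*$ and $|Pv|_*$ agree up to a factor $2$, for all $v$ and all tame norms. The Remez and Markov inequalities for polynomials give, with $\alpha=1/D$,
$$\mathrm{meas}\{s\in J':|g_t(s)v|_*\le\eta\sup_{J'}|g_tv|_*\}\ll\eta^\alpha|J'|,\tag{2.1}$$
$$\|v\|_{t,s}\ll e^{m\delta t}\sup_J\|g_tv\|\qquad(s\in J).\tag{2.2}$$
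Here $v\ne0$, and $J'$ is any subinterval of the dilate of $J$.

The next lemma is a relative form of the Kleinbock–Margulis estimate, in the spirit of [dS].

**Lemma 2.2.** *Let $t$ be large, $J$ short, $|\cdot|_*$ tame and $R\ge2$. There is a rational subspace $W\subset V$ such that*
$$\sup_J|g_tp_W|_*\le R^{2\dim W}$$
*and, for $s\in J$ outside a set of measure $O(R^{-\alpha}|J|)$, every $v\in V_{\mathbb Z}$ with $|g_t(s)v|_*\le R$ lies in $W$.*

*Proof.* Choose $W$ minimizing $F(W)=R^{-2\dim W}\sup_J|g_tp_W|_*$. Then $F(W)\le F(0)=1$. For rational $W'\supset W$ put
$$f_{W'}(s)=R^{-2\dim W'}|g_t(s)p_{W'}|_*/F(W).$$
These functions satisfy (2.1), have supremum at least $1$ on $J$, and only finitely many are below $1$ at any point.

Apply [KM, Theorem 4.1] to the poset of rational $W'\supsetneq W$. It gives, for $s$ outside a set of measure $O(R^{-\alpha}|J|)$, a chain on which $2/R\le f_{W'}(s)\le1$, such that $f_{W''}(s)\ge1$ for every other $W''$ comparable with the whole chain. Adjoin $W$ to the chain, noting that $f_W(s)\le1$.

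Let $v\in V_{\mathbb Z}\setminus W$, and let $W'$ be the largest member of the chain not containing $v$. Then $W''=W'+\mathbb Rv$ is comparable with the chain, so
$$2/R\le f_{W''}(s)\le R^{-2}|g_t(s)v|_*\,f_{W'}(s).$$
Hence $|g_t(s)v|_*\ge2R$. ∎

We apply this to multiples of the norms
$$|v|_S=(\|v\|^2+S^2\|Y(s)v\|^2)^{1/2},$$
where $Y(s)$ is a smooth family of endomorphisms and $1\le S\le e^{O(\sqrt t)}$. These norms are tame. They vary by a factor of at most $2$ as $s$ ranges over a short interval, so we may freeze $Y$ on each such interval. Diagonalizing the quadratic form on $gW$ shows that the induced norm satisfies
$$|gp_W|_S\ge\|gp_W\|\max\big(1,\ S\|Y|_{gW}\|\big).\tag{2.3}$$

### 2.3. Unipotent segments

Let $U=\{u_r=\exp rY\}\le L$ be unipotent. For $g\in L$, let $\mathbf H_g$ be the smallest $\mathbb Q$-subgroup containing $g^{-1}Ug$, and let $\mathfrak h_g$ be its real Lie algebra.

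Let $g_j\in L$, and let $I_j\ni0$ be intervals with $|I_j|\to\infty$. Let $\nu_j$ be the image of normalized Lebesgue measure on $I_j$ under $r\mapsto u_rg_j\Gamma$. Call a sequence of vectors $v_j$ in a fixed representation *slow* if $\sup_j\sup_{r\in I_j}\|u_rg_jv_j\|<\infty$. By Markov's inequality, a slow sequence satisfies
$$\|g_jv_j\|+|I_j|\,\|Yg_jv_j\|=O(1).\tag{2.4}$$

We use three known facts.

**(U1)** If $\sup_{I_j}\|u_rg_jp_W\|\ge1$ for all large $j$ and all rational $W\subset\mathbb R^N$, then $(\nu_j)$ is tight. Its limits are $U$-invariant.

**(U2)** If $\nu_j$ converges to a probability measure giving positive mass to $\{g\Gamma:\mathbf H_g=\mathbf H\}$, then $\gamma_jp_{\mathfrak h}\in\bigwedge\mathfrak l$ is slow for some $\gamma_j\in\Gamma$.

**(U3)** A $U$-invariant probability measure for which $\mathbf H_g=\mathbf L$ almost everywhere is $L$-invariant.

Fact (U1) follows from [KM, Theorem 5.2] and the properness of $X\to X_N$. By Ratner's theorems [R] and [S1, Proposition 3.2], the orbit $Ug\Gamma$ equidistributes in $g\mathbf H_g(\mathbb R)^\circ\Gamma$. This gives (U3), and identifies the set in (U2) as a singular stratum. Then (U2) is the Dani–Margulis linearization theorem [DM], in the form [S2, Theorem 4.1], applied to a compact subset of positive measure of that stratum.

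### 2.4. A law of large numbers

Write $\phi'\phi^{-1}=\sum_\mu Z_\mu$, where $\mathrm{Ad}(a_t)Z_\mu=e^{\mu t}Z_\mu$. Say that $s$ has *speed* $\lambda$ if $Z_\lambda(s)\ne0$ and every $Z_\mu$ with $\mu>\lambda$ is flat at $s$. Let $(t_j)$ be as in Theorem 1, and put $\ell_j=\lfloor\sqrt j\rfloor$ and $S_j=2^{\ell_j}$.

**Proposition 2.3.** *For almost every $s$ of speed $\lambda>0$ there are intervals $I_j\ni0$ with $|I_j|\asymp S_j$ such that, with $Y=Z_\lambda(s)$ and $g_j=g_{t_j}(s)$,*
$$\frac1T\sum_{j\le T}\big(f(g_j\Gamma)-\nu_j(f)\big)\to0\qquad\text{for all }f\in C_c(X).$$

*Proof.* By separability it suffices to treat one $f$. Let $E_k$ be conditional expectation for the partition of $K$ into $2^k$ equal intervals. Put $k_j=\lfloor\lambda t_j/\log2\rfloor$, $F_j(s)=f(g_{t_j}(s)\Gamma)$ and, for large $j$,
$$\Delta_j=E_{k_j+\ell_j}F_j-E_{k_j-\ell_j}F_j.$$
These functions are bounded, and $\Delta_i\perp\Delta_j$ when $j-i\ge C\sqrt j$. So $\|\sum_{j\le T}\Delta_j\|_2^2\ll T^{3/2}$. Borel–Cantelli along $T=i^4$, together with boundedness, gives $T^{-1}\sum_{j\le T}\Delta_j\to0$ almost everywhere.

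Now fix $s$ of speed $\lambda$, put $t=t_j$, and let $h(r)=g_t(s+re^{-\lambda t})g_t(s)^{-1}$. For $|r|\ll S_j=e^{o(t)}$ we have $h'=(Y+O(e^{-ct}))h$ for some $c>0$. The matrix $Y$ is nilpotent, so $\|u_{\pm r}\|=e^{o(t)}$. Gronwall's inequality, applied to $u_{-r}h(r)$, gives $h(r)=(I+o(1))u_r$ uniformly.

By uniform continuity of $f$, we get $E_{k_j+\ell_j}F_j(s)=F_j(s)+o(1)$ and $E_{k_j-\ell_j}F_j(s)=\nu_j(f)+o(1)$. Here $I_j$ is the rescaled partition interval containing $s$. ∎

Equidistribution at integer times, with respect to an $a_t$-invariant measure, implies equidistribution in continuous time: apply it to $\int_0^1f(a_t\,\cdot)\,dt$. So we need only consider sequences.

## 3. Proof of Theorem 1

### 3.1. Equidistribution

After conjugating $G$, $a_t$ and $\phi$, we may assume $x=\Gamma$. Replace $\mathbf L$ by the smallest $\mathbb Q$-subgroup containing $G$. This group is connected and perfect, and every $G$-fixed rational vector is now $L$-fixed. We must prove equidistribution in $X$.

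Let $V=\bigwedge\mathbb R^N\oplus\bigwedge\mathfrak l$. For $v\in\bigwedge V$, let $v'$ be its component in the $G$-invariant complement of the $G$-fixed vectors. Apply §2.1 to the functions $\pi_+\phi(\cdot)v'$. We may then assume that $\phi$ is a curve and that, for some $m$ and $\kappa>0$,
$$\|v\|_{t,s}\gg e^{\kappa t}\|v'\|\qquad(s\in K,\ t\ge0).\tag{3.1}$$

If all $Z_\mu$ with $\mu>0$ were flat at $s$, then every $\phi^{(i)}(s)\phi(s)^{-1}$ would preserve $\ker\pi_+$. This contradicts (3.1) for a nonzero $v$ with $\phi(s)v$ contracted by $a_t$. Hence all but countably many $s$ have positive speed. Fix one of the finitely many possible speeds $\lambda$, and put $Y=Z_\lambda$.

Take $\delta=\kappa/(2m)$ and $R_j=\exp(j^{1/4})$. At time $t_j$, partition $K$ into short intervals and apply Lemma 2.2 with $R_j$ and $|\cdot|_{S_j}$. By Borel–Cantelli, for almost every $s$ and all large $j$ there is a rational subspace $W_j$ containing every integer $v$ with $|g_jv|_{S_j}\le R_j/2$. By (2.2), (2.3) and (3.1), it satisfies
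$$\|p_{W_j}'\|\ll e^{-\kappa t_j/2}R_j^{2\dim V}\to0,\tag{3.2}$$
$$\|g_jp_{W_j}\|\,\|Y|_{g_jW_j}\|\ll R_j^{2\dim V}/S_j\to0.\tag{3.3}$$
Fix such an $s$, of speed $\lambda$, for which Proposition 2.3 holds.

**Claim.** *Along any subsequence, a slow sequence $v_j\in V_{\mathbb Z}$ eventually consists of $L$-fixed vectors.*

Suppose instead that, along a subsequence, no $v_j$ is fixed. By (2.4), $v_j\in W_j$ for large $j$. Pass to a further subsequence so that $W_j$ converges to a subspace $W_\infty$, of dimension $k$ say. By (3.2) and $\|p_{W_j}\|\ge1$, this subspace is $G$-invariant.

Let $\pi:V\to W_\infty$ be a $G$-equivariant projection. As $G$ acts trivially on $\bigwedge^kW_\infty$,
$$\|(\wedge^k\pi)g_jp_{W_j}\|=\|(\wedge^k\pi)p_{W_j}\|\ge\tfrac12\tag{3.4}$$
for large $j$.

Suppose that $Y$ acts nontrivially on $W_\infty$. Since $Y\pi=\pi Y$, the map $\pi$ sends the unit ball of $g_jW_j$ to a bounded set within $O(\|Y|_{g_jW_j}\|)$ of the proper subspace $W_\infty\cap\ker Y$. So the left side of (3.4) is $O(\|g_jp_{W_j}\|\,\|Y|_{g_jW_j}\|)$, contradicting (3.3).

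Thus $Y$ acts trivially on $W_\infty$. By simplicity, so does $G$. Therefore, for large $j$,
$$\|v_j\|\le2\|\pi v_j\|=2\|\pi g_jv_j\|=O(1).$$
Along a subsequence, $v_j$ is a constant vector. It lies in $W_\infty$, so it is $G$-fixed, hence $L$-fixed. This proves the claim.

An $L$-fixed vector $p_W$ has norm at least $1$, so the claim and (U1) show that $(\nu_j)$ is tight. Suppose a limit gives positive mass to $\{g\Gamma:\mathbf H_g=\mathbf H\}$. By (U2) and the claim, $\mathfrak h$ is an ideal of $\mathfrak l$. It contains a conjugate of $Y$, hence $Y$, hence $\mathfrak g$. So $\mathbf H=\mathbf L$. By (U3), $\nu_j$ converges to the $L$-invariant measure. Proposition 2.3 now gives the equidistribution, and in particular $\overline{Gx}=X$.

### 3.2. Nondegenerate maps are expanding

For analytic curves this goes back to [S4]. We give a direct proof. Order the weights so that $w_1\le\dots\le w_n$, and suppose that $\pi_+u(y(\cdot))v$ is flat at $s$.

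The complex polynomials $P$ with $P\circ y$ flat at $s$ form a prime ideal containing no nonzero polynomial of degree at most $1$. Its zero set $\mathcal Z\subset\mathbb C^n$ is irreducible and lies in no hyperplane, and $\pi_+u(\cdot)v$ vanishes on it. Let $e_0^*,\dots,e_n^*$ be the standard rows. We can choose $N+1$ rows $(1,z)$, $z\in\mathcal Z$, such that any $N$ vectors among these and $e_1^*,\dots,e_n^*$ are independent.

Given a basis $(\eta_i)$ of rows and real numbers $(\mu_i)$ with sum zero, define the matrix $A$ by $\eta_iA=\mu_i\eta_i$. Call these data *admissible* if $\exp(tA)v$ is bounded for $t\ge0$. Two properties hold.

- For a fixed basis, the admissible $(\mu_i)$ form a convex set. This follows by decomposing $v$ into weight vectors.
- A row with smallest $\mu_i$ may be replaced by any other row completing the basis. Indeed, the new matrix $A'$ has $\exp(tA')\exp(-tA)$ bounded for $t\ge0$.

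We claim, for $k=n,\dots,1$, that the weights
$$(w_1+\dots+w_k,\,-w_1,\dots,-w_k,\,0,\dots,0)$$
are admissible on $(\eta_0,e_1^*,\dots,e_k^*,\eta_{k+1},\dots,\eta_n)$, for any distinct chosen rows $\eta_i$. For $k=n$ this is the hypothesis. Given the claim for $k$, replace $e_k^*$ by another chosen row $\eta_k$. Interchanging the roles of $\eta_0$ and $\eta_k$ gives a second admissible system on the same basis. The convex combination that gives $\eta_k$ weight zero is the claim for $k-1$.

At $k=1$, the same interchange shows that both $\pm(w_1,-w_1,0,\dots,0)$ are admissible on $(\eta_0,\dots,\eta_n)$. So the corresponding matrix kills $v$. By symmetry, the stabilizer algebra of $v$ contains all traceless matrices that are diagonal in any basis of chosen rows.

Fix one such basis. The stabilizer algebra is then the sum of the corresponding Cartan subalgebra and some root spaces. The remaining chosen row $\eta$ has all coordinates nonzero. The projection onto $\eta$ along the $\eta_j$, $j\ne i$, is diagonal in another basis of chosen rows, and it has a nonzero component in each root space $(i,j)$. So all root spaces occur, and $v$ is fixed. ∎

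## 4. Proof of Theorem 2

Rescale time so that $a_t=e^{-t/N}\mathrm{diag}(e^t,1,\dots,1)$. Matrices $b\in M_N(\mathbb R)$ are acted on by conjugation, written $g\cdot b$. Let $\mathfrak z$ be the space of matrices acting on the row space $\Xi$ by a scalar.

### 4.1. The obstructions

If $\omega(\mathcal A)<\infty$, then $\Xi$ kills no nonzero rational vector. In that case the second condition in (3) is equivalent to:
$$\mathfrak z\text{ contains no non-scalar rational matrix.}\tag{4.1}$$

To see this, suppose a non-scalar rational $b$ acts on $\Xi$ by $\zeta$, and let $P$ be the minimal polynomial of $\zeta$. Then $\Xi P(b)=0$, so $P(b)=0$. Hence $\deg P\ge2$, and the $\zeta$-eigenspace has dimension $N/\deg P$ and is defined over the real field $\mathbb Q(\zeta)$.

Conversely, suppose $\Xi\subset T$, where $T$ has dimension $r$ and is defined over a field $\mathbb Q(\zeta)$ of degree $N/r\ge2$. The sum of the conjugates $T^\sigma$ is rational and contains $\Xi$. So it is the whole space, and the sum is direct. The matrix acting on each $T^\sigma$ by $\sigma(\zeta)$ is rational, non-scalar and in $\mathfrak z$.

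Clearly (1) implies (2). Assume (2), and let $y\in\mathcal A$ be generic.

If $\omega(\mathcal A)>\omega>n$, take large $v$ with $|\Xi v|\le\|v\|^{-\omega}$, and put $e^t=\|v\|^{1+\omega}$. Then $\|a_tu(y)v\|\ll e^{-ct}$, where $c=\frac1N-\frac1{1+\omega}>0$. The orbit is therefore far in the cusp throughout $[(1-c/2)t,t]$, contradicting genericity.

If $b\in\mathfrak z$ is a non-scalar integer matrix, then $a_tu(y)\cdot b$ converges to some $b_\infty$. By discreteness, every accumulation point $g\Gamma$ of the orbit has $g^{-1}\cdot b_\infty\in\Gamma\cdot b$. Such points form a null set, again a contradiction.

So (2) implies (3). From now on we assume (∗), and put
$$g_t(s)=a_tu(y(s)),\qquad Y(s)=\begin{pmatrix}0&y'(s)\\0&0\end{pmatrix}.$$
Every $s$ has speed $1$, and $Y(s)$ has rank one.

### 4.2. Good times

For a rational $W\subset\mathbb R^N$ of dimension $0<k<N$, put
$$\vartheta_W=\max_{v\in W,\ \|v\|=1}|\Xi v|,\qquad D_W(t)=e^{-kt/N}\|p_W\|\max(1,e^t\vartheta_W).$$
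The expanded component of $u(y)p_W$ is $e_0\wedge\iota_\xi p_W$, where $\xi=(1,y)$ and $\iota$ denotes contraction. It is linear in $\xi$, and for bounded $y$ its norm is comparable to $\|p_W\|\,\|\xi|_W\|$. The derivatives of $(1,y(s))$ of order at most $n$ span $\Xi$. So, with $m=n$,
$$\|p_W\|_{t,s}\gg D_W(t).\tag{4.2}$$
Let $\mathcal T_\kappa$ be the set of $t\ge0$ such that $D_W(t)\ge e^{\kappa t}$ for all such $W$.

**Lemma 4.1.** *If $\omega(\mathcal A)<n$, then $\mathcal T_\kappa$ contains all large $t$, for some $\kappa>0$ depending only on $n$ and $\omega(\mathcal A)$. If $\omega(\mathcal A)\le n$, then the upper density of $\mathbb N\setminus\mathcal T_\kappa$ tends to $0$ with $\kappa$.*

*Proof.* Let $\sigma>\max(\omega(\mathcal A)+1,n)$. By Minkowski's theorem, $W$ contains an integer vector $v\ne0$ with $\|v\|\ll\|p_W\|^{1/k}$. Hence $\vartheta_W\gg\|v\|^{-\sigma}\gg\|p_W\|^{-\sigma/k}$. Using $\max(1,x)\ge x^{k/\sigma}$, we get
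$$D_W(t)\gg_\sigma e^{kt(1/\sigma-1/N)}.$$
This proves the first assertion. If $\omega(\mathcal A)\le n$, it gives $D_W(t)\ge e^{-o(t)}$ uniformly in $W$.

The function $\log D_W$ is V-shaped, with slopes of absolute value at least $1/N$ and corner at $-\log\vartheta_W$. Moving towards the corner and using the lower bound just obtained, we find that for $t_j\asymp T_j\to\infty$,
$$\log D_{W_j}(t_j)\le o(T_j)\quad\Longrightarrow\quad-\log\vartheta_{W_j}=t_j+o(T_j).\tag{4.3}$$

Suppose the second assertion fails. Then there are $\kappa_j\to0$ and $T_j\to\infty$ such that the sets $[1,2]\cap T_j^{-1}(\mathbb N\setminus\mathcal T_{\kappa_j})$ have $\gg T_j$ elements. Along a subsequence they converge in the Hausdorff metric to a compact set $E$, which has positive measure. We show that $E$ is countable.

Let $\lambda_i(t)$ be the successive minima of $\mathbb Z^N$ for the norm
$$[v]_t=e^{-t/N}\max(\|v\|,e^t|\Xi v|).$$
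Their logarithms are $1$-Lipschitz. Passing to a subsequence, $T_j^{-1}\log\lambda_i(\tau T_j)\to f_i(\tau)$ uniformly on $[1,2]$. The lower bound for $D_W$ gives $f_1\ge0$. Minkowski's second theorem gives $\sum f_i(\tau)=\tau\dim\mathcal A$, so $f_N>0$.

If $\log D_{W_j}(t_j)\le o(T_j)$, then (4.3) shows that the Minkowski vector of $W_j$ has $[v]_{t_j}\le e^{o(T_j)}$. Thus $f_1=0$ on $E$, and $E$ is covered by the sets $E_k=\{f_k=0<f_{k+1}\}$, $0<k<N$.

Let $\tau,\tau'\in E_k$ with $|\tau-\tau'|<f_{k+1}(\tau)$. For large $j$, vectors realizing the first $k$ minima at time $\tau'T_j$ are shorter than $\lambda_{k+1}$ at time $\tau T_j$. So the first $k$ minima span the same subspace $W_j$ at both times. For independent integer vectors $v_1,\dots,v_k\in W$, expanding $\iota_\xi(v_1\wedge\dots\wedge v_k)$ gives $D_W(t)\ll\prod[v_i]_t$. Hence (4.3) applies to $W_j$ at both times, and $\tau=\tau'$. So each $E_k$ is discrete, and $E$ is countable, a contradiction. ∎

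**Lemma 4.2.** *There is $\alpha=\alpha(n,\kappa)>0$ such that, for large $t\in\mathcal T_\kappa$, $1\le S\le e^{\sqrt t}$ and $\eta>0$,*
$$\mathrm{meas}\{s\in K:|g_t(s)z|_S\le\eta S^{1/N}\text{ for some }z\in\mathbb Z^N\setminus0\}\ll\eta^\alpha.$$
*The same holds in the dual representation.*

*Proof.* We may assume $\eta$ is small. Apply Lemma 2.2 with $\delta=\kappa/(2n)$, $R=(2\eta)^{-1/2}$ and the norm $R^3S^{-1/N}|\cdot|_S$. The resulting subspace, of dimension $k$, satisfies $\sup_J|g_tp_W|_S\le R^{-k}S^{k/N}$.

If $0<k<N$, this supremum is $\gg e^{\kappa t/2}$ by (2.2) and (4.2). If $k=N$, it is $\gg S$ by (2.3). Both are impossible, so $W=0$, and the estimate follows. In the dual representation, use that a rational subspace and its annihilator have equal covolumes. ∎

### 4.3. No slow vectors

Assume (3), and fix $\kappa>0$. Recall that $S_t=2^{\lfloor\sqrt t\rfloor}$.

**Proposition 4.3.** *For almost every $s$, as $t\to\infty$ in $\mathbb N\cap\mathcal T_\kappa$,*
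$$\min_v\big(\|g_t(s)v\|+S_t\|Yg_t(s)v\|\big)\to\infty.$$
*Here $v$ ranges over the $p_W$ with $0\ne W\subsetneq\mathbb R^N$ rational, and over the non-scalar integer matrices.*

*Proof.* Fix $C$, and write $g=g_t(s)$ and $S=S_t$. We show that, almost surely, the minimum exceeds $C$ for large $t$.

**Subspaces.** Suppose $h=\|gp_W\|\le C$ and $\|Ygp_W\|\le C/S$. Put $W'=gW$. Since $Y$ has rank one,
$$\|Y|_{W'}\|\,\|Y^{\mathsf T}|_{W'^\perp}\|=\|Y\|\,\|\mathrm{pr}_{W'^\perp}Y|_{W'}\|\ll(Sh)^{-1}.$$
So one of the two factors on the left is $\ll\min(1,(Sh)^{-1/2})\le(Sh)^{-1/(2N)}$.

Apply Minkowski's theorem in $W'$, or in $W'^\perp$, respectively. We obtain a nonzero vector $z$ of $g\mathbb Z^N$, or of its dual, with $|z|_{S'}\ll1$, where $S'=S^{1/(2N)}$. By Lemma 4.2 this happens on a set of measure $O(S^{-c})$ for some $c>0$. This is summable in $t$.

**Matrices.** If $\|g\cdot b\|\le C$, the characteristic polynomial of $b$ lies in a finite set. Fix one such polynomial $\chi$, and let $\Sigma$ be the set of non-scalar integer matrices with characteristic polynomial $\chi$. In block form,
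$$u(y)\cdot\begin{pmatrix}b_1&b_2\\b_3&b_4\end{pmatrix}=\begin{pmatrix}b_1+yb_3&b_2+yb_4-(b_1+yb_3)y\\b_3&b_4-b_3y\end{pmatrix}.$$
The flow multiplies the upper right block by $e^t$ and fixes the diagonal blocks.

The upper right block vanishes for $b\in\mathfrak z$. Conversely, if it is flat at some $s$, then the Taylor series of $(1,y)$ is an eigenvector of $b$. The eigenvalue is a root of the characteristic polynomial, hence constant, so $b\in\mathfrak z$. Also, the derivative of the lower right block determines $b_3$. Therefore, for a suitable $m$,
$$\|b\|_{t,s}\gg\|b\|+e^t\,\mathrm{dist}(b,\mathfrak z).\tag{4.4}$$
Put $\ell=N(N+1)$ and $\Sigma^*=\{b\in\Sigma:\mathrm{dist}(b,\mathfrak z)\le\|b\|^{-\ell}\}$.

*Matrices in $\Sigma^*$.* Let $b\in\Sigma^*$ with $Q\le\|b\|<2Q$. Then $b$ acts on $\Xi$ by a scalar $\zeta$, up to an error $O(Q^{-\ell})$. As $\chi(b)=0$, we get $|\chi(\zeta)|\ll Q^{N-\ell}$. So $\zeta$ is within $O(Q^{-N})$ of a root of $\chi$.

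If $b$ and $b'$ give the same root, each column $v$ of $b-b'$ has $\|v\|\ll Q$ and $|\Xi v|\ll Q^{-N}$. Since $\omega(\mathcal A)<N$, this forces $b=b'$ for large $Q$. Hence $\sum_{b\in\Sigma^*}\|b\|^{-1}<\infty$.

If $\|b\|$ is large and $\|g_t(s)\cdot b\|\le C$ for some $t\ge0$, then $\|b_3\|\gg\|b\|$ and $\|b_4-b_3y(s)\|\ll1$. This confines $s$ to a set of measure $O(\|b\|^{-1})$ that is independent of $t$. So for almost every $s$, only finitely many $b\in\Sigma^*$ ever occur. By (4.1), each has a nowhere flat upper right block. Hence $\|g_t(s)\cdot b\|\to\infty$ for all but finitely many $s$.

*Multiplicity.* Put $R=\exp(t^{1/4})$. By Lemma 4.2 and Minkowski's second theorem, there is a set $\mathcal E_t$ of measure $O(R^{-c})$ outside which:

- $g\mathbb Z^N$ has $N$ independent vectors of length at most $R$;
- $g\mathbb Z^N$ has no nonzero vector $z$ with $|z|_{S^{1/N}}\le R^4$.

We claim that for $s\notin\mathcal E_t$ and $t$ large, at most $N$ matrices $b\in\Sigma$ have $|g\cdot b|_S\le2R^2$.

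Let $w=g\cdot b$ for such a $b$, and put $\dot\xi=(0,y'(s))$. The first row of $[Y,w]$ is $\dot\xi w-w_{00}\dot\xi$, which is therefore $O(R^2/S)$. As $\chi(w)=0$, the entry $w_{00}$ is within $O(R^2S^{-1/N})$ of a root of $\chi$.

If two distinct matrices gave the same root, their difference $\tilde w$ would satisfy $\|\tilde w\|\ll R^2$ and $\|Y\tilde w\|\ll R^2S^{-1/N}$, where $Y\tilde w$ is the matrix product. Now $\tilde w$ maps $g\mathbb Z^N$ into itself, and it does not kill all $N$ short independent vectors. This gives a nonzero lattice vector with $|z|_{S^{1/N}}\ll R^3$, which is excluded. The claim follows.

*Matrices outside $\Sigma^*$.* For $b\in\Sigma\setminus\Sigma^*$, (4.4) gives $\|b\|_{t,s}\gg e^{t/(\ell+1)}$. Take $\delta$ small and freeze the norm on a short interval $J$. By (2.2), $\sup_J|g_t\cdot b|_S>R^2$ for large $t$.

For each such $b$, consider the maximal dyadic subintervals $J'\subset J$ on which $|g_t\cdot b|_S\le R^2$. The bound fails on the parent of $J'$. Applying (2.1) to the parent, the part of $J'$ where $|g_t\cdot b|_S\le2C$ has measure $O(R^{-c}|J'|)$.

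Those $J'$ that are at least half covered by $\mathcal E_t$ have union of measure at most $2\,\mathrm{meas}(\mathcal E_t\cap J)$. By the multiplicity bound, the lengths of the others, summed over all $b$, total at most $2N|J|$. So the set of $s\in K$ at which some $b\in\Sigma\setminus\Sigma^*$ has $|g_t(s)\cdot b|_S\le C$ has measure $O(R^{-c})$. This is summable in $t$. ∎

### 4.4. Conclusion

The following argument is a variant of one in [ES]. Fix $s$ satisfying Proposition 2.3 with $t_j=j$, and Proposition 4.3 for all $\kappa=1/i$.

By (U1), the measures $\nu_t$, $t\in\mathbb N\cap\mathcal T_\kappa$, are tight. Let $\mathcal M_\kappa$ be their set of limit points. Suppose a member of $\mathcal M_\kappa$ gives positive mass to $\{g\Gamma:\mathbf H_g=\mathbf H\}$. We show that $\mathfrak h$ acts irreducibly on $\mathbb R^N$.

By (U2), some $\gamma_tp_{\mathfrak h}$ is slow along a subsequence. Let $v$ be any vector with finite orbit under $\Gamma'=\mathrm{Stab}_\Gamma(p_{\mathfrak h})$. Then $\gamma_tv$ is slow too. Indeed, by tightness, for at least half of the $r\in I_t$ we can write $u_rg_t\gamma_t=h\gamma$, with $h$ bounded and $\gamma\in\Gamma$. Then $\gamma p_{\mathfrak h}$, and hence $\gamma v$, lies in a fixed finite set. So the polynomial $u_rg_t\gamma_tv$ is bounded on half of $I_t$, hence on all of it.

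By Proposition 4.3, it follows that $\Gamma'$ preserves no nonzero proper rational subspace, and has no finite orbit of non-scalar rational matrices. In particular, the images of the elements of $\mathfrak h$ span $\mathbb R^N$, and their common kernel is zero.

Choose $g$ with $\mathbf H=\mathbf H_g$, and put $Y'=g^{-1}\cdot Y$. An $\mathbf H$-invariant rational subspace $W$ either lies in $\ker Y'$ or contains the line $\mathrm{im}\,Y'$. By minimality, $\mathbf H$ then acts trivially on $W$ or on $\mathbb R^N/W$. So $W=0$ or $W=\mathbb R^N$.

The commutant of $\mathfrak h$ in $M_N(\mathbb Q)$ is therefore a division algebra. Its action on the line $\mathrm{im}\,Y'$ embeds it in $\mathbb R$, so it is a number field. The group $\Gamma'$ acts on it with finite orbits, so it equals $\mathbb Q$. By the Jacobson density theorem, $\mathfrak h$ is irreducible on $\mathbb R^N$.

Now let $\nu$ be a weak-$*$ limit of $T^{-1}\sum_{t\le T}\delta_{g_t(s)\Gamma}$. It is $a_1$-invariant. By Proposition 2.3, it is the barycentre of a limit of the distributions $T^{-1}\sum_{t\le T}\delta_{\nu_t}$ on the compact space of measures of mass at most $1$. By Lemma 4.1, that limit is carried by $\bigcup_\kappa\mathcal M_\kappa$. So $\nu$ is a $U$-invariant probability measure, and $\mathfrak h_g$ is irreducible for $\nu$-almost every $g\Gamma$.

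The function $g\Gamma\mapsto\|gp_{\mathfrak h_g}\|$ is well defined, and $\mathfrak h_{a_tg}=\mathfrak h_g$. Poincaré recurrence in both time directions shows that $a_t$ fixes $gp_{\mathfrak h_g}$ for almost every $g\Gamma$. Thus $\mathfrak k=g\cdot\mathfrak h_g$ splits into eigenspaces $\mathfrak k_{-1}\oplus\mathfrak k_0\oplus\mathfrak k_1$.

The subspace $\mathbb Re_0+\mathfrak k_{-1}e_0$ is $\mathfrak k$-invariant, so $\mathfrak k_{-1}$ is the full lower left block. Dually, $\mathfrak k_1$ is the full upper right block. These blocks generate $\mathfrak{sl}_N$. By (U3), $\nu$ is the Haar measure. So (3) implies (1). ∎

## 5. Proof of Theorem 3

Assume (∗). For the block $2^k\le q<2^{k+1}$, put
$$\varepsilon_i=\psi_i(2^k),\qquad V_k=2^k\varepsilon_1\cdots\varepsilon_n,\qquad\tau_k=2^{-k}\min_i\varepsilon_i.$$
Let $\mathcal N_k(s)$ and $\Psi_k$ be the contributions of this block to $\mathcal N(y(s),Q)$ and $\Psi(Q)$. Monotonicity gives
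$$\Psi_k\ll V_k,\qquad\sum_{2^k\le Q}V_k\ll\Psi(Q),\qquad\tau_{k+1}\le\tau_k/2.\tag{5.1}$$

### 5.1. One block

**Lemma 5.1.** *There is $c>0$, depending only on $n$ and, in case (b), on $\omega(\mathcal A)$, with the following property. Fix $A\ge1$. Let $k$ and $M$ be large, with $V_k\ge k^{-2}$ and $M\le\max(k^A,V_k)$. There is a set $G_k(M)\subset K$, independent of $Q$ and depending on $M$ only through $\max(M,V_k)$, such that $F_k=\mathcal N_k\mathbf 1_{G_k(M)}$ satisfies:*

*(i) $K\setminus G_k(M)$ has measure $O(M^{-c})$ and is a disjoint union of intervals of length at least $M\tau_k/V_k$;*

*(ii) $\int_KF_k=\Psi_k+O(V_kM^{-c})$;*

*(iii) $\int_IF_k\le(\Psi_k+O(V_kM^{-c}))|I|+O(M\tau_k)$ for every interval $I\subset K$;*

*(iv) $F_k$ is a sum of $O(V_k/\tau_k)$ indicator functions of intervals.*

*The implied constants do not depend on the $\psi_i$.*

*Proof.* Write $V=V_k$ and $\tau=\tau_k$, and renumber so that $\varepsilon_1$ is the smallest $\varepsilon_i$. Put
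$$H=\max(M,V)\le2^k,\qquad S=H/V\le k^{A+2},\qquad\rho=H^{-1/(2N)}.$$

Consider the translated lattice, of covolume $1/V$,
$$\Lambda(s)=\Big\{\Big(2^{-k}q,\ \frac{qy_1(s)-\theta_1-p_1}{\varepsilon_1},\ \dots,\ \frac{qy_n(s)-\theta_n-p_n}{\varepsilon_n}\Big):(q,p)\in\mathbb Z^N\Big\}.$$
Then $\mathcal N_k(s)=\#(\Lambda(s)\cap\Omega)$, where
$$\Omega=\{x:\ 1\le x_0<2,\ \lfloor2^kx_0\rfloor\le Q,\ |x_i|<\psi_i(\lfloor2^kx_0\rfloor)/\varepsilon_i\text{ for }1\le i\le n\}.$$
We have $V\,\mathrm{vol}\,\Omega=\Psi_k$. Since the $\psi_i$ are monotone, the $O(\rho)$-neighbourhood of $\partial\Omega$ has volume $O(\rho)$.

Put
$$\beta=(0,\,y_1'(s)\varepsilon_1/\varepsilon_1,\,\dots,\,y_n'(s)\varepsilon_1/\varepsilon_n),\qquad\mathcal C=[-1,1]^N+[-S,S]\beta.$$
Then $\beta$ is bounded and $\mathrm{vol}\,\mathcal C\ll S$. When $s$ moves to $s+r\tau$ with $|r|\le2S$, a point $x\in\Lambda(s)$ with $x_0=O(1)$ moves to
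$$x(r)=x+rx_0\beta+O(S^2\tau)=x+rx_0\beta+O(\rho).\tag{5.2}$$

**Good points.** Call $s$ *good* if the translates of $\rho\,\mathcal C$ by $\Lambda(s)$ cover $\mathbb R^N$. If $s$ is not good, Mahler's transference theorem gives a nonzero vector of the dual lattice that is $O(1/\rho)$ on $\mathcal C$. Explicitly, there is a nonzero $(z_0,z)\in\mathbb Z\times\mathbb Z^n$ with
$$|z_0+z\cdot y(s)|<R2^{-k},\qquad|z\cdot y'(s)|<\frac R{S\varepsilon_1},\qquad|z_i|<\frac R{\varepsilon_i},\tag{5.3}$$
where $R\asymp1/\rho$. As $R<2^k$, we have $z\ne0$.

In case (a) we use [BKM, Theorem 1.4]. For a curve satisfying (∗), and for $0<\Delta\le1$, $\Delta'>0$ and $T_i\ge1$, it concerns the set of $s$ for which
$$|z_0+z\cdot y(s)|<\Delta,\qquad|z\cdot y'(s)|<\Delta',\qquad|z_i|<T_i$$
has an integer solution with $z\ne0$. It bounds the measure of this set by
$$O\Big(\max\big(\Delta,\ (\Delta\Delta'T_1\cdots T_n/\max_iT_i)^{1/N}\big)^{1/(2n-1)}\Big).$$
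For (5.3), the maximum equals $RH^{-1/N}\asymp H^{-1/(2N)}$.

In case (b), put $e^t=2^k/\varepsilon_1$. Then (5.3) implies $|g_t(s)(z_0,z)|_S\ll RH^{-1/N}S^{1/N}$, and Lemmas 4.1 and 4.2 apply.

In both cases the points that are not good have measure $O(H^{-c})$. We may take $c\le1/(2N)$.

Partition $K$ into intervals of length between $S\tau$ and $2S\tau$. Let $G_k(M)$ be the union of those containing a good point. This gives (i).

**Counting.** Let $J$ be a partition interval containing a good point $s$, and put $I_0=(J-s)/\tau$. The lattice underlying $\Lambda(s)$ has a fundamental domain $\mathcal D\subset\rho\,\mathcal C$.

By (5.2), the points $x\in\Lambda(s)$ that give a solution somewhere in $J$ lie in a bounded dilate of $\mathcal C$. The sets $x+\mathcal D$ are disjoint, so there are $O(SV)$ such points. Each gives a solution on an interval, because the $y_i$ are monotone. This proves (iv).

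Let $\Omega^\pm$ be the outer and inner $C\rho$-neighbourhoods of $\Omega$, and let $I^\pm$ be the outer and inner $C\rho S$-neighbourhoods of $I_0$, where $C$ is a large constant. Put
$$\Phi^\pm(x)=\mathrm{meas}\{r\in I^\pm:x+rx_0\beta\in\Omega^\pm\}.$$
Shears preserve volume, so $\int\Phi^\pm=|I^\pm|\,\mathrm{vol}\,\Omega^\pm$.

Let $x_0\in[\frac12,3]$ and $v=e+\sigma\beta\in\mathcal D$, with $\|e\|_\infty\le\rho$ and $|\sigma|\le\rho S$. Define $r'$ by $r'(x_0+v_0)+\sigma=rx_0$. Then
$$(x+v)+r'(x_0+v_0)\beta=x+rx_0\beta+e.$$
Moreover $dr'/dr=1+O(\rho)$, and $|r'-r|\ll\rho S$ for $|r|\ll S$. With (5.2), this gives
$$(1-O(\rho))\,\Phi^-(x+v)\le\mathrm{meas}\{r\in I_0:x(r)\in\Omega\}\le(1+O(\rho))\,\Phi^+(x+v).$$
For other values of $x_0$, all three terms vanish. Average over $v\in\mathcal D$ and sum over $x\in\Lambda(s)$. The result is
$$\frac1{|J|}\int_J\mathcal N_k=V\,\mathrm{vol}\,\Omega+O(\rho V)=\Psi_k+O(\rho V).\tag{5.4}$$
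Together with (i), this proves (ii).

If $V\le M$, then (iii) follows from (5.4), since the at most two partition intervals only partly inside $I$ contribute $O(S\tau V)=O(M\tau)$.

If $V>M$, then $S=1$. At every point of $J$ the lattice then has a fundamental domain of diameter $O(\rho)$. So $\mathcal N_k=\Psi_k+O(\rho V)$ pointwise on $J$, which gives (iii). ∎

### 5.2. Summing the blocks

Take $A=2/c$.

**Negligible blocks.** Blocks with $V_k<k^{-2}$ contribute $O(1)$ to $\Psi$. On such a block, enlarge the $\psi_i$ to constants, equal in case (b), so that $V_k=k^{-2}$. By (i) and (ii) with $M=k^A$, the set of $s$ having a solution in the block has measure $O(k^{-2})$. So these blocks almost surely contribute $O_s(1)$ solutions. Discard them, and also finitely many initial blocks.

**First truncation.** For the remaining blocks put
$$\mathcal N_k^*=\mathcal N_k\mathbf 1_{G_k(k^A)},\qquad\mathcal N^*=\sum_{2^k\le Q}\mathcal N_k^*.$$
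By (i) and Borel–Cantelli, $\mathcal N(y(s),Q)=\mathcal N^*(s)+O_s(1)$ almost surely, uniformly in $Q$. By (ii), $\int\mathcal N_k^*\ll V_k$. With (5.1), this proves the theorem when $\Psi$ is bounded.

**Second truncation.** Now let $\Psi=\Psi(Q)$ be large, and put $M=\Psi^{1/3}$. Blocks with $\max(k,V_k)\le M$ contribute $O(M^2)$ both to $\Psi$ and to $\int\mathcal N^*$. For the other blocks let $F_k=\mathcal N_k\mathbf 1_{G_k(M)}$. We claim that
$$\|\mathcal N_k^*-F_k\|_1\ll V_kM^{-c}.\tag{5.5}$$

If $M>k^A$, then $V_k>M$ and the two functions coincide. If $M\le k^A$, use
$$\|\mathcal N_k^*-F_k\|_1=\int(\mathcal N_k^*-F_k)+2\int_{K\setminus G_k(k^A)}F_k.$$
The first term is $O(V_kM^{-c})$, by (ii) applied at both scales. The set $K\setminus G_k(k^A)$ has measure $O(M^{-c})$ and consists of intervals of length at least $M\tau_k/V_k$. So (iii) gives the same bound for the second term. This proves (5.5).

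**Variance.** For $k\le l$, write $F_k$ as in (iv), and apply (iii) for $F_l$ on each interval. Using $\tau_l/\tau_k\le2^{k-l}$, we get
$$\int F_kF_l\le\big(\Psi_k+O(V_kM^{-c})\big)\big(\Psi_l+O(V_lM^{-c})\big)+O(MV_k2^{k-l}).$$
By (ii) and (5.1), the variance of $\sum F_k$ is therefore $O(\Psi^2M^{-c}+M\Psi)$. With (5.5), this gives
$$\|\mathcal N^*-\Psi\|_1\ll\Psi M^{-c/2}+(M\Psi)^{1/2}+M^2\ll\Psi^{1-4\gamma},\qquad\gamma=c/24.$$

Choose $Q_j$ with $\Psi(Q_j)=j^{1/\gamma}+O(1)$. At $Q=Q_j$, the set where $|\mathcal N^*-\Psi|>\Psi^{1-\gamma}$ has measure $O(j^{-3})$. By Borel–Cantelli, the asserted formula holds almost surely along $(Q_j)$. Both $\mathcal N$ and $\Psi$ are monotone in $Q$, and $\Psi(Q_{j+1})-\Psi(Q_j)\ll\Psi(Q_j)^{1-\gamma}$. So the formula holds for all $Q$. ∎
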